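\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\sM}{\mathscr M}
\newcommand{\sT}{\mathscr T}
\newcommand{\sH}{\mathscr H}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Automorphisms of the moduli space of smooth hypersurfaces}
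\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the moduli space of smooth complex hypersurfaces of degree $d\ge 3$ in $\PP^{n-1}$, where $n\ge 3$. We prove that the identity is the only biholomorphic automorphism of $M$, except for plane cubics and cubic surfaces, where this is false. This is the analogue for hypersurfaces of the rigidity of the moduli space of curves, which goes back to Royden. It follows that an automorphism of the complement of the discriminant moves every hypersurface by a projectivity. The main step uses a period map to compare the Kobayashi metric with the Euclidean metric on the space of equations, near the discriminant of binary forms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
In 1971 Royden~\cite{royden} proved that every biholomorphic automorphism of the Teichm\"uller space of closed surfaces of genus $g\ge 2$ comes from a mapping class. In particular, for $g\ge 3$ the moduli orbifold of curves has no automorphisms besides the identity. Earle and Kra~\cite{earlekra} extended the theorem to punctured surfaces. In genus $0$ their result says that the moduli orbifold of smooth binary forms of degree $d\ge 5$ has no nontrivial automorphisms. Lin~\cite{lin} studied the space of binary forms itself: for $d\ge 5$, an automorphism of the complement of the discriminant in $\PP^d$ sends every configuration of $d$ points to a projectively equivalent one. Bruno and Mella~\cite{brunomella} and Massarenti~\cite{massarenti} determined the automorphisms of the Deligne--Mumford compactifications. Farb~\cite{farb} discusses many rigidity problems of this kind.

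Binary forms define hypersurfaces of dimension $0$, and one would like to have the same theorems in every dimension. For the moduli orbifold of cubic surfaces, the absence of automorphisms was proved by Baldi, Farb, Javanpeykar and Stover~\cite{bfjs}. That orbifold is the complement of the nodal divisor in a ball quotient, and they show that the divisor can be recognized in the fundamental group. We are not aware of a result for any other hypersurfaces of dimension at least $2$, or for plane curves of arbitrary degree.

Neither method is available in general. Royden's proof depends on an exact description of the Kobayashi metric, which is not known for hypersurfaces, and only a few moduli spaces of hypersurfaces are known to be open subsets of locally symmetric varieties. There is always the GIT compactification, but it is not evident that an automorphism extends to it.

In this paper we solve the problem for all degrees and dimensions.

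\subsection{The main result}
Throughout the paper
\[
n\ge 3,\qquad d\ge 3,\qquad (n,d)\ne(3,3).
\]
Let $U_n\subset\CC[x_1,\dots,x_n]_d$ be the set of forms which define a smooth hypersurface. Thus $\PP U_n$ is the complement of the discriminant. Let
\[
\sM:=[\PP U_n/\PGL_n],\qquad M:=\PP U_n/\PGL_n
\]
be the moduli orbifold and its coarse space. The universal cover $\sT$ of $\sM$ is a complex manifold, see Subsection~\ref{ss:unif}. We let $\Pi\subset\Aut(\sT)$ be the group of deck transformations, so that $\sM=[\sT/\Pi]$. Automorphisms are biholomorphic; we do not assume that they are algebraic.

\begin{theorem}\label{thm:main}
The spaces $\sM$, $M$ and $\PP U_n$ have the following properties.
\begin{itemize}
\item[i)] The orbifold $\sM$ has no nontrivial automorphism. That is, $\Pi$ is its own normalizer in $\Aut(\sT)$.
\item[ii)] If $(n,d)\ne(4,3)$, the only automorphism of the complex space $M$ is the identity.
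\item[iii)] If $(n,d)\ne(4,3)$, every automorphism of $\PP U_n$ has the form $[f]\mapsto a([f])\cdot[f]$, where $a\colon\PP U_n\to\PGL_n$ is holomorphic.
\end{itemize}
\end{theorem}

The proof needs only rough information on the Kobayashi metric, and only along one subvariety. An automorphism of $\sM$ fixes the Fermat hypersurface, and it is determined by its differential at that point. For $d\ge 4$ it also fixes each of the hypersurfaces
\begin{equation}\label{eq:binary}
g(x_1,x_2)+x_3^d+\dots+x_n^d=0 .
\end{equation}
Its derivative in the directions normal to this family is given by matrix-valued covariants of the binary form $g$, which are defined away from the discriminant. With the help of a period map we show that these covariants grow too slowly to have a pole along the discriminant. Hence they extend to the whole space of binary forms, and so they are scalars. This determines the differential at the Fermat point.

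\begin{remark}
The exceptions in Item~(ii) are necessary. For plane cubics $M$ is the affine line. For cubic surfaces $M$ is the complement of a divisor of degree $4$ in $\PP(1,2,3,4,5)$. The equation of that divisor does not involve the last coordinate, and rescaling this coordinate gives automorphisms of $M$.
\end{remark}

\begin{remark}
Royden determined all automorphisms of Teichm\"uller space. Item~(i) concerns the automorphisms of $\sT$ which descend to $\sM$, and we do not claim that $\Aut(\sT)=\Pi$.
\end{remark}

\subsection{Structure of the paper}
In Section~\ref{sec:orbifold} we recall how periods bound the Kobayashi metric of $\sT$ from below, and we show that hypersurfaces with automorphisms occur in codimension at least $2$. In Section~\ref{sec:fermat} we normalize an automorphism so that it fixes the Fermat point and commutes with its stabilizer. In Section~\ref{sec:sums} we prove that a normalized automorphism is the identity on the family~\eqref{eq:binary}, or on a similar family built from ternary forms if $d=3$. Section~\ref{sec:estimate} contains the estimate for the Kobayashi metric near the discriminant. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

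\section{The moduli orbifold and its Kobayashi metric}\label{sec:orbifold}

\subsection{Uniformization}\label{ss:unif}
We let $\GL_n$ act on the span of $x_1,\dots,x_n$. For $f\in U_n$, let $\Aut(f)\subset\PGL_n$ be the stabilizer of $[f]$, and let
\[
R(f):=\CC[x_1,\dots,x_n]/(\partial_1f,\dots,\partial_nf)
\]
be the Jacobian ring. It is classical that $\Aut(f)$ is finite, and trivial for general $f$. The tangent space of $\sM$ at $f$ is $R(f)_d$. An element of $\Aut(f)$ acts on it through any lift to $\GL_n$ which fixes $f$.

The group $\Aut(f)$ acts faithfully on the cohomology of the hypersurface, and level structures give a finite \'etale cover of $\sM$ by a smooth variety~\cite{jl}. Therefore $\sT$ is a manifold. The action of $\Pi$ on $\sT$ is faithful and properly discontinuous, and the stabilizer of a point over $f$ is $\Aut(f)$.

For $v\in R(f)_d$, let $\|v\|_f$ be the infimum of the numbers $1/r$ such that there is a holomorphic map $s\mapsto f_s$ from $\{|s|<r\}$ to $U_n$ with $f_0=f$, whose derivative at $0$ has class $v$. A disc in $U_n$ gives a disc in $\sM$, which lifts to $\sT$. Conversely every disc in $\sT$ arises in this way, because principal bundles on a disc are trivial. Thus $\|\cdot\|_f$ is the infinitesimal Kobayashi metric of $\sT$. It is preserved by all automorphisms of $\sT$.

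\subsection{A lower bound from periods}\label{ss:periods}
Passing to cyclic covers produces useful period maps for hypersurfaces, see Carlson and Toledo~\cite{ct}. We will use an iterated cover. Fix a multiple $N=qd$ of $d$ with $N\ge n$. For $f\in U_n$ let
\[
f^+:=f+x_{n+1}^d+\dots+x_N^d ,
\]
and let $\HH_f$ be the primitive middle cohomology of $\{f^+=0\}\subset\PP^{N-1}$. These spaces form a polarized variation of Hodge structure on $U_n$. We write $\|\cdot\|_H$ for the Hodge norm.

Let $\Omega$ be the contraction of $dx_1\wedge\dots\wedge dx_N$ with the Euler field. For a form $P$ of degree $(p-q)d$ in $N$ variables, let
\[
\omega_f(P):=(p-1)!\,\Res\frac{P\,\Omega}{(f^+)^p}\in F^{N-1-p}\HH_f .
\]
By Griffiths~\cite{griffiths}, this induces isomorphisms $R(f^+)_{(p-q)d}\cong\HH_f^{N-1-p,\,p-1}$. In particular $F^{N-1-q}\HH_f$ is the line spanned by $\omega_f(1)$. The Gauss--Manin derivative in the direction of a form $v$ of degree $d$ is
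\begin{equation}\label{eq:gm}
\nabla_v\,\omega_f(P)=-\omega_f(vP).
\end{equation}

\begin{proposition}\label{prp:schwarz}
There is a constant $c>0$ such that, for all $f\in U_n$ and $v\in\CC[x_1,\dots,x_n]_d$,
\begin{equation}\label{eq:schwarz}
\|v\|_f\ \ge\ c\,\frac{\|\omega_f(v)^{N-2-q,\,q}\|_H}{\|\omega_f(1)\|_H}.
\end{equation}
The manifold $\sT$ is Kobayashi hyperbolic. If an automorphism of $\sT$ fixes a point, and its differential there is the identity, then it is the identity.
\end{proposition}

\begin{proof}
By the Schwarz lemma of Griffiths and Schmid~\cite[\S9]{gs}, the Higgs field of a polarized variation of Hodge structure on the unit disc has norm at the origin bounded in terms of the Hodge numbers alone. Together with~\eqref{eq:gm}, this gives~\eqref{eq:schwarz}. Since $R(f)_d$ injects into $R(f^+)_d$, the right hand side of~\eqref{eq:schwarz} is a norm on $R(f)_d$, and it depends continuously on $f$. Hence $\sT$ is hyperbolic. The last assertion is Cartan's uniqueness theorem for hyperbolic manifolds~\cite[\S5.5]{kobayashi}.
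\end{proof}

\subsection{Hypersurfaces with automorphisms}
The next result is needed only for Items~(ii) and~(iii) of Theorem~\ref{thm:main}.

\begin{proposition}\label{prp:codim}
Suppose that $(n,d)\ne(4,3)$. Let $f\in U_n$ and $1\ne\gamma\in\Aut(f)$. Then the subspace of $R(f)_d$ fixed by $\gamma$ has codimension at least $2$.
\end{proposition}

\begin{proof}
In suitable coordinates $\gamma$ lifts to a matrix $\diag(\lambda_1,\dots,\lambda_n)$ fixing $f$. Call a pair $\{i,j\}$ \emph{mixed} if $\lambda_i\ne\lambda_j$, and call a monomial of degree $d$ \emph{moving} if it is not fixed. Let $e\ge n-1$ be the number of mixed pairs and let $\nu$ be the number of moving monomials. Since $R(f)_d$ is the cokernel of the equivariant injection $\mathfrak{gl}_n\to\CC[x_1,\dots,x_n]_d$, the codimension in question is $\nu-2e$. Notice that if $\{i,j\}$ is mixed and $y$ is a monomial of degree $d-1$, then at least one of $x_iy$, $x_jy$ is moving.

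\smallskip
\noindent\emph{The case $d\ge5$.} Each mixed pair is the support of at least two moving monomials. Fix a mixed pair $\{i,j\}$ and a third index $l$. Each of the sets
\[
\{x_i^{d-2}x_jx_l,\ x_i^{d-3}x_j^2x_l\},\qquad \{x_i^{d-3}x_jx_l^2,\ x_i^{d-4}x_j^2x_l^2\}
\]
contains a further moving monomial. Hence $\nu\ge 2e+2$.

\smallskip
\noindent\emph{The case $d=4$.} If $n=3$, then $\sM$ is the orbifold of non-hyperelliptic curves of genus $3$, and the statement is classical~\cite[Ch.~XII, \S2]{acg}. Let $n\ge4$. A triple of indices which contains two mixed pairs is the support of at least one moving monomial, and a triple which contains three is the support of at least two. So there are at least $e(n-2)/2\ge e$ moving monomials in exactly three variables. If every mixed pair is the support of at least two moving monomials, then $\nu\ge 3e\ge 2e+2$. Otherwise $x_i^3x_j$ and $x_ix_j^3$ are both fixed for some mixed pair, and hence $x_i^4$ and $x_j^4$ are moving. As each mixed pair is the support of at least one moving monomial, we get $\nu\ge e+e+2$.

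\smallskip
\noindent\emph{The case $d=3$, $n\ge5$.} Let $n_1,n_2,\dots$ be the multiplicities of the eigenvalues. For fixed $l$, the number of $(i,j)$ with $\lambda_i\lambda_j\lambda_l=1$ is at most $\sum n_\alpha^2=n^2-2e$, by Cauchy--Schwarz. Thus there are at least $2ne$ ordered triples with $\lambda_i\lambda_j\lambda_l\neq1$, and at least $e$ of them have the form $(i,i,j)$. Burnside's formula for the action of $S_3$ on these triples gives $6\nu\ge 2ne+3e$, that is,
\[
\nu-2e\ \ge\ (2n-9)e/6 .
\]
The right hand side exceeds $1$ unless $n=5$ and the multiplicities are $(4,1)$ or $(3,2)$, with $e=4$ or $e=6$ respectively. In these two cases sort the monomials by their degree in the second eigenspace. The four groups have sizes $20,10,4,1$, respectively $10,12,9,4$, and two consecutive groups cannot both be fixed. Hence $\nu\ge 11$, respectively $\nu\ge14$.
\end{proof}

\section{The Fermat point}\label{sec:fermat}

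\subsection{Set up and statement}
Let $F=x_1^d+\dots+x_n^d$, and fix a point $o\in\sT$ over $F$. The Hessian of $F$ is a multiple of $(x_1\cdots x_n)^{d-2}$, so every automorphism of $F$ is monomial. Hence the stabilizer of $o$ in $\Pi$ is
\[
\Gamma:=\Aut(F)=A\rtimes S_n,\qquad A:=\mu_d^n/\mu_d .
\]
The action of $S_n$ on $A$ is faithful. Let $\zeta=e^{2\pi\sqrt{-1}/d}$, and let $h_i\in A$ multiply $x_i$ by $\zeta$ and fix the other variables.

The tangent space $T:=T_o\sT=R(F)_d$ has a basis consisting of the monomials of degree $d$ with all exponents at most $d-2$. We call them the \emph{basic monomials}. The group $A$ acts on them by pairwise distinct characters.

We say that an automorphism $\Phi$ of $\sT$ is \emph{normalized} if it normalizes $\Pi$, fixes $o$, and commutes with every element of $\Gamma$.

\begin{proposition}\label{prp:normalize}
Let $\Phi\in\Aut(\sT)$ normalize $\Pi$. Then $\gamma\Phi$ is normalized for some $\gamma\in\Pi$.
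\end{proposition}

The proof comes after two lemmas.

\subsection{Two lemmas on the Fermat group}

\begin{lemma}\label{lmm:fermat}
Let $f\in U_n$. If $\Aut(f)$ has a subgroup $A'\cong(\ZZ/d)^{n-1}$, then $f$ is projectively equivalent to $F$.
\end{lemma}

\begin{proof}
Commutators of lifts to $\GL_n$ define an alternating pairing $A'\times A'\to\CC^*$. Let $A_0$ be its radical, and write $[A':A_0]=r^2$. As a module over the inverse image of $A'$ in $\GL_n$, the space $\CC^n$ is a sum of $n/r$ irreducible modules of dimension $r$. The lifts of elements of $A_0$ act on each of them by scalars. So $A_0$ embeds in the $d$-torsion of a torus of dimension $n/r-1$, and we get
\[
d^{\,n-n/r}\le r^2 .
\]
This fails for $r\ge4$, because then $n-n/r\ge r-1$ and $3^{r-1}>r^2$. For $r=3$ it forces $(n,d)=(3,3)$. For $r=2$ it fails because then $n\ge4$. Hence $r=1$, and after a change of coordinates $A'=A$.

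Now all monomials of $f$ have the same exponents modulo $d$. Two distinct monomials of degree $d$ with this property are pure powers. Since $f$ is smooth, it follows that $f=\sum c_ix_i^d$ with all $c_i\ne0$.
\end{proof}

\begin{lemma}\label{lmm:classes}
The elements of $\Gamma$ with exactly $n$ conjugates are the nontrivial powers of $h_1,\dots,h_n$.
\end{lemma}

\begin{proof}
These powers have $n$ conjugates. Suppose that $\gamma\in\Gamma$ has image $\sigma\ne1$ in $S_n$. Then $\sigma$ has at least $n-1$ conjugates. Over each of them lie at least two conjugates of $\gamma$, because $\gamma$ does not centralize $A$. So $\gamma$ has at least $2(n-1)>n$ conjugates.

Suppose that $\gamma\in A$ has $n$ conjugates. Its stabilizer in $S_n$ has index $n$. Such a subgroup is the stabilizer of an index, unless $n=6$ and it is the doubly transitive group $\PGL_2(\FF_5)$. In both cases it has a subgroup which fixes an index $i$ and is transitive on the others. Hence all entries of $\gamma$ except the $i$-th are equal.
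\end{proof}

\subsection{Proof of Proposition~\ref{prp:normalize}}
The stabilizer of $\Phi(o)$ in $\Pi$ is $\Phi\Gamma\Phi^{-1}\cong\Gamma$. By Lemma~\ref{lmm:fermat} the point $\Phi(o)$ lies over $F$, so we may assume that $\Phi(o)=o$. Let $\alpha$ be the automorphism of $\Gamma$ given by conjugation by $\Phi$. We must show that $\alpha$ is inner.

By Lemma~\ref{lmm:classes}, $\alpha$ permutes the subgroups $\langle h_i\rangle$. After composing $\Phi$ with an element of $S_n$, we have $\alpha(h_i)=h_i^{e_i}$ with $e_i\in(\ZZ/d)^*$. The relation $h_1\cdots h_n=1$ shows that all $e_i$ are equal, say to $e$. The operators $h_1$ and $h_1^e$ on $T$ are conjugate by $d\Phi_o$. Since $d\le(n-1)(d-2)$, each of $0,\dots,d-2$ occurs as the exponent of $x_1$ in a basic monomial. So the only $d$-th root of unity which is not an eigenvalue of $h_1$ is $\zeta^{-1}$, while for $h_1^e$ it is $\zeta^{-e}$. Thus $e=1$, and $\alpha$ is the identity on $A$.

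It follows that $d\Phi_o$ is diagonal in the basis of basic monomials. Moreover, for $\tau\in S_n$ the element $\alpha(\tau)\tau^{-1}$ centralizes $A$, and hence it lies in $A$. Take $\tau=(i,i+1)$ and write $\alpha(\tau)=t\tau$, with $t=\diag(t_1,\dots,t_n)$ and $t_j\in\mu_d$. A basic monomial fixed by $\tau$ is also fixed by $d\Phi_o\circ\tau\circ d\Phi_o^{-1}$, and therefore by $t$. Apply this to
\[
x_ix_{i+1}x_l^{d-2}\quad\text{and}\quad x_ix_{i+1}x_l^{d-3}x_{l'},\qquad l,l'\notin\{i,i+1\}.
\]
We find that $t_it_{i+1}=t_l^2$ and $t_l=t_{l'}$. So, up to a scalar, $t$ has entries $s_i,s_i^{-1}$ in positions $i,i+1$ and $1$ elsewhere, for some $s_i\in\mu_d$.

Choose $a\in A$ with $a_i/a_{i+1}=s_i$ for $1\le i<n$. Then $\alpha$ agrees with conjugation by $a$ on $A$ and on all adjacent transpositions, hence on $\Gamma$. \qed

\section{Sums of a binary or ternary form and a Fermat form}\label{sec:sums}

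\subsection{The family}
Let $m=2$ if $d\ge4$, and $m=3$ if $d=3$. In both cases $m<n$. Let $U_m$ be the set of smooth forms of degree $d$ in $x_1,\dots,x_m$, and for $g\in U_m$ let
\[
f_g:=g+x_{m+1}^d+\dots+x_n^d\in U_n .
\]
We introduce the following objects.
\begin{enumerate}
\item $B\cong\mu_d^{n-m}$ is the subgroup of $A$ generated by $h_{m+1},\dots,h_n$.
\item $\Sigma$ is the connected component through $o$ of the fixed locus of $B$ in $\sT$. It is a submanifold, and $T_o\Sigma$ is spanned by the basic monomials in $x_1,\dots,x_m$.
\item $Z$ is the group of elements of $\Pi$ which centralize $B$ and preserve $\Sigma$. Thus $Z\cap\Gamma=A\rtimes S_m$.
\item $K$ is the kernel of the action of $Z$ on $\Sigma$. Thus $B\subset K\subset\Gamma$.
\end{enumerate}

\begin{lemma}\label{lmm:stack}
Let $G:=(\GL_m\times\mu_d^{n-m})/\mu_d$. The map $g\mapsto f_g$ induces isomorphisms of analytic stacks
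\[
[U_m/G]\cong[\Sigma/Z],\qquad [\PP U_m/\PGL_m]\cong[\Sigma/(Z/B)] .
\]
The first one is compatible with the maps to $\sM$.
\end{lemma}

\begin{proof}
Consider the stack of smooth hypersurfaces equipped with a homomorphism from $B$ to their group of projective automorphisms. We compute in two ways its connected component which contains $F$ with the given action. From the presentation $\sM=[\sT/\Pi]$ we get $[\Sigma/Z]$.

On the other hand, homomorphisms $B\to\PGL_n$ are rigid up to conjugation. The centralizer of $B$ in $\PGL_n$ is $(\GL_m\times(\CC^*)^{n-m})/\CC^*$. The component through $[F]$ of the fixed locus of $B$ in $\PP U_n$ consists of the points $[g+\sum_{l>m}c_lx_l^d]$ with $g\in U_m$ and $c_l\ne0$. Our stack is the quotient of this component by the centralizer. Normalizing all $c_l$ to be $1$, we get $[U_m/G]$.

The kernel of $G\to\PGL_m$ acts transitively on the fibers of $U_m\to\PP U_m$, with stabilizer $B$. This gives the second isomorphism.
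\end{proof}

By the lemma, $K/B$ is the automorphism group of a general point of $\PP U_m$. There are two cases.

If $d\ge5$, then $K=B$. The orbifold $[\Sigma/(Z/K)]$ is the quotient of the Teichm\"uller space of the sphere with $d$ punctures by the mapping class group $\Mod_{0,d}$, which is allowed to permute the punctures.

If $d\in\{3,4\}$, then $[\Sigma/(Z/K)]$ is the quotient of the upper half plane by $\PSL_2(\ZZ)$. The form $g$ defines a curve of genus $1$, namely a plane cubic or a double cover of $\PP^1$. The group $K/B$ has a characteristic subgroup $E\cong(\ZZ/m)^2$, induced by the translations of order dividing $m$. It has index $2$ if $d=3$ and index $1$ if $d=4$. The action of $Z$ on $E$ by conjugation is the monodromy action on $m$-torsion points, so its image is $\SL_2(\FF_m)$. The subgroup $K$ acts on $E$ through $\pm1$.

\subsection{The action of a normalized automorphism}

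\begin{proposition}\label{prp:sigma}
A normalized automorphism $\Phi$ is the identity on $\Sigma$. If $d\ge4$, it commutes with every element of $Z$.
\end{proposition}

\begin{proof}
Clearly $\Phi$ preserves $\Sigma$, and it normalizes $Z$ and $K$. Lift $\Phi|_\Sigma$ to the universal cover of $\Sigma$. If $d\ge5$, the lift belongs to $\Mod_{0,d}$, because this is the full automorphism group of Teichm\"uller space~\cite{earlekra}. If $d\in\{3,4\}$, the lift normalizes $\PSL_2(\ZZ)$, which is its own normalizer in $\PSL_2(\mathbb R)$. In both cases $\Phi$ acts on $\Sigma$ as some $z\in Z$. Since $z$ fixes $o$, we have $z\in A\rtimes S_m$.

We may modify $z$ by an element of $K$, and we claim that in this way we can arrange that $z=h_1^j$ for some $j$. If $d\ge5$, then $z\in A$, because $d\Phi_o$ is diagonal while $(1,2)$ exchanges the distinct monomials $x_1^2x_2^{d-2}$ and $x_1^{d-2}x_2^2$. The claim follows, since $A=\langle h_1\rangle B$. If $d\in\{3,4\}$, then $T_o\Sigma$ is the line spanned by $x_1x_2x_3$ or by $x_1^2x_2^2$. On it $z$ acts by an $m$-th root of unity and $h_1$ by a primitive one. The claim follows, since an element of $Z\cap\Gamma$ which acts trivially on $T_o\Sigma$ lies in $K$.

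Let $\Psi:=z^{-1}\Phi$. It normalizes $Z$ and it is the identity on $\Sigma$. Hence
\[
\kappa(\gamma):=\Psi\gamma\Psi^{-1}\gamma^{-1}\in K\qquad\text{for all }\gamma\in Z .
\]
Since $\Phi$ is normalized, $\kappa(\gamma)=z^{-1}\gamma z\gamma^{-1}$ for $\gamma\in Z\cap\Gamma$.

\smallskip
\noindent\emph{The case $d\ge5$.} Here $K=B$ is central in $Z$, so $\kappa\colon Z\to B$ is a homomorphism. It is trivial on $B$ and on $h_1$. The group $Z/B$ is a quotient of $\Mod_{0,d}$, whose abelianization is generated by the class of a half twist. The element $h_1$ rotates the regular $d$-gon of roots of $x_1^d+x_2^d$ by one step, so up to inversion it is a product of $d-1$ half twists. Therefore the order of the image of $\kappa$ divides $d-1$. Since $B$ has exponent $d$, the homomorphism $\kappa$ is trivial. In particular $h_1^j$ commutes with the transposition $(1,2)$. As $n\ge3$, this forces $h_1^j=1$. So $\Phi=\Psi$, and both assertions hold.

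\smallskip
\noindent\emph{The case $d\in\{3,4\}$.} Let $\beta\in\GL_2(\FF_m)$ be the automorphism of $E$ given by conjugation by $\Psi$. Since $\kappa$ takes values in $K$, the image of $\beta$ in $\PGL_2(\FF_m)$ centralizes $\PSL_2(\FF_m)$. Hence this image is trivial. On the other hand $\Phi$ centralizes $K$, so $\beta$ is conjugation by $h_1^{-j}$. At the point $o$ the group $E$ is generated by the cyclic permutation of $x_1,\dots,x_m$ together with $\diag(1,-1)$ if $d=4$, or $\diag(1,\zeta,\zeta^2)$ if $d=3$. One sees that $h_1$ acts on $E$ as a nontrivial transvection, which has order $m$ in $\PGL_2(\FF_m)$. Thus $m$ divides $j$, and $z\in K$. This proves that $\Phi$ is the identity on $\Sigma$.

Finally let $d=4$. We may now take $z=1$ and $\Psi=\Phi$. Both $\Phi$ and $\gamma\Phi\gamma^{-1}$ centralize $K$, so $\kappa(\gamma)$ lies in the center of $K$. That center is $B$, because $K/B=E$ and the commutator of $h_1^2$ and $(1,2)$ is $h_1^2h_2^2\ne1$. Hence $\kappa\colon Z\to B$ is a homomorphism, trivial on $K$ and on $h_1$. Now $Z/K$ is a quotient of $\PSL_2(\ZZ)=\ZZ/2*\ZZ/3$, in which $h_1$ is the image of an element of order $2$. So the order of the image of $\kappa$ divides $3$. Since $B$ has exponent $4$, the homomorphism $\kappa$ is trivial.
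\end{proof}

\section{The Kobayashi metric near the discriminant}\label{sec:estimate}

\subsection{Statement of the estimate}
In this section $d\ge4$. Let $V_k:=\CC[x_1,x_2]_k$, with a fixed norm $|\cdot|$, and let $\Delta$ be the discriminant on $V_d$. We fix
\begin{equation}\label{eq:ky}
1\le k\le d-2,\qquad y=x_3^{b_3}\cdots x_n^{b_n}\ \text{ of degree } d-k, \text{ with all } b_l\le d-2 .
\end{equation}
Let $g_t\in V_d$ be a holomorphic family, defined near $t=0$. Assume that $g_0$ has exactly $d-1$ distinct roots and that $\Delta(g_t)$ has a simple zero at $t=0$. We write $f_t:=g_t+x_3^d+\dots+x_n^d$.

\begin{proposition}\label{prp:estimate}
There are constants $C,r>0$ such that, for all $P\in V_k$ and all sufficiently small $t\ne0$,
\[
C^{-1}\,\bigl|\log|t|\bigr|^{-r}\,|P|\ \le\ \|Py\|_{f_t}\ \le\ C\,|t|^{-k/d}\,|P| .
\]
\end{proposition}

What matters is that the ratio of the two bounds is $o(|t|^{-1})$. Below, $C$ and $c$ denote positive constants, independent of $t$ and $P$, which may change from line to line.

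\subsection{The upper bound}
Let $|P|=1$. Suppose that $s$ is small and that $f_t+sPy$ is singular at $x=(x',x'')$, where $x'=(x_1,x_2)$. We use the maximum norm on coordinates, and we scale $x$ so that $|x|=1$.

The vanishing of the partial derivatives with respect to $x_3,\dots,x_n$ gives
\[
|x''|^{d-1}\le C\,|s|\,|x''|^{d-k-1},\qquad\text{hence}\qquad |x''|^k\le C\,|s| .
\]
As $s$ is small, it follows that $|x'|=1$. The vanishing of the other two partial derivatives gives
\[
|\nabla g_t(x')|\le C\,|s|\,|x''|^{d-k}\le C\,|s|^{d/k}.
\]
Up to a constant, $\Delta(g)$ is the resultant of $\partial_1g$ and $\partial_2g$. So for $i=1,2$ the form $\Delta(g)\,x_i^{2d-3}$ is a combination of $\partial_1g$ and $\partial_2g$, with coefficients which are polynomials in $x'$ and $g$. We conclude that
\[
|t|\le C\,|\Delta(g_t)|\le C\,|\nabla g_t(x')|\le C\,|s|^{d/k}.
\]
Thus $f_t+sPy\in U_n$ for $|s|<c\,|t|^{k/d}$. This proves the upper bound.

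\subsection{The lower bound}
We work on the sector $0\le\arg t\le2\pi$ of a small punctured disc, where all our flat bundles have flat frames. We write $a\approx b$ if both $a/b$ and $b/a$ are bounded by a constant times a power of $|\log|t||$. By Schmid's norm estimates~\cite[\S6]{schmid}, a vector $\xi$ in the fiber at $t$ of a polarized variation of Hodge structure satisfies
\begin{equation}\label{eq:schmid}
\|\xi\|_H\ \approx\ \text{the largest absolute value of a coordinate of $\xi$ in a flat frame.}
\end{equation}

\smallskip
\noindent{\bf Step (1): Hodge types.} The group $\mu_d^{N-2}$, acting on $x_3,\dots,x_N$, preserves $f_t^+$ and the Hodge decomposition of $\HH_{f_t}$. The classes $\omega_{f_t}(1)$ and $\omega_{f_t}(Py)$ are eigenvectors. Their characters differ by that of $y$, which is nontrivial. Since $\omega_{f_t}(Py)\in F^{N-2-q}$ and $\omega_{f_t}(1)$ spans $F^{N-1-q}$, the class $\omega_{f_t}(Py)$ has pure type $(N-2-q,q)$. By Proposition~\ref{prp:schwarz},
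\begin{equation}\label{eq:ratio}
\|Py\|_{f_t}\ \ge\ c\,\frac{\|\omega_{f_t}(Py)\|_H}{\|\omega_{f_t}(1)\|_H}.
\end{equation}

\smallskip
\noindent{\bf Step (2): Reduction to curves.} This is an instance of the theorem of Sebastiani and Thom~\cite{st}. For a smooth form $\varphi$ of degree $d$ in any number of variables, let
\[
\sH(\varphi):=\CC[x]\big/\operatorname{span}\{\partial_iQ-Q\,\partial_i\varphi\}
\]
be the top twisted de Rham cohomology. It is graded by the degree modulo $d$, and as $\varphi$ varies it carries the flat connection $\nabla_v[Q]=-[vQ]$. We use two standard comparisons, see~\cite{griffiths,dimca}. Both are compatible with the connections.
\begin{enumerate}
\item The map $[Q]\mapsto\omega_f(Q)$ identifies the degree $0$ part of $\sH(f^+)$ with $\HH_f$.
\item For $g\in U_2$, the space $\sH(g)$ is identified with $H^1(\{g=1\},\CC)$. The class of $Q\in V_j$ corresponds to a nonzero constant, depending only on $j$ and $d$, times the class of
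\[
\eta_Q:=Q\,(x_1dx_2-x_2dx_1).
\]
\end{enumerate}
Directly from the definition,
\[
\sH(f_t^+)=\sH(g_t)\otimes\sH(x_3^d)\otimes\dots\otimes\sH(x_N^d),
\]
and $1,x,\dots,x^{d-2}$ is a basis of $\sH(x^d)$. Hence $[Q]\mapsto[Qy]$ and $[Q]\mapsto[Q]$ are horizontal injections of $\sH(g_t)$ into $\sH(f_t^+)$. In flat frames they are given by constant matrices.

Let $\pi_t(Q)$ be the largest absolute value of the periods of $\eta_Q$ over a flat basis of $H_1(\{g_t=1\},\ZZ)$. By~\eqref{eq:schmid},
\begin{equation}\label{eq:periods}
\|\omega_{f_t}(Py)\|_H\approx\pi_t(P),\qquad \|\omega_{f_t}(1)\|_H\approx\pi_t(1).
\end{equation}

\smallskip
\noindent{\bf Step (3): Periods of curves.} Choose an affine coordinate $z$ on $\PP^1$ such that $\infty$ is not a root of $g_0$. Let $z_1,\dots,z_d$ be the roots of $g_t$, where $z_1,z_2$ are the two which collide. Then $|z_1-z_2|$ is comparable to $|t|^{1/2}$. The curve $\{g_t=1\}$ is the open subset $\{w\ne0\}$ of the smooth plane curve $C_t=\{w^d=g_t\}$, and $H^1(C_t,\CC)$ injects into its cohomology. For $Q\in V_j$ we have $\eta_Q=Q(z)\,dz/w^{j+2}$ up to a constant.

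If $j\le d-3$, this form is holomorphic on $C_t$. By~\eqref{eq:schmid} applied to $H^1(C_t)$,
\begin{equation}\label{eq:l2}
\pi_t(Q)^2\ \approx\ \int_{\CC}\frac{|Q(z)|^2}{|g_t(z)|^{2(j+2)/d}}\,|dz\wedge d\bar z| .
\end{equation}
Take $Q=1$. Since $4/d\le1$, the integrand is at most $C|z-z_1|^{-1}|z-z_2|^{-1}$ near the double root of $g_0$. This region contributes $O(|\log|t||)$, and the contribution of its complement is bounded. Hence $\pi_t(1)$ is bounded above by a constant times a power of $|\log|t||$.

If $k\le d-3$, take $Q=P$ in~\eqref{eq:l2}. The integral is at least $c|P|^2$, as one sees by restricting it to the unit disc, where $g_t$ is bounded.

If $k=d-2$, then $\eta_P$ is the pull-back of $P(z)\,dz/g_t(z)$, up to a constant. Integrating around the punctures, and using that the numbers $g_t'(z_i)$ are bounded, we get
\[
\pi_t(P)\ \ge\ c\,\max_i\frac{|P(z_i)|}{|g_t'(z_i)|}\ \ge\ c\,\max_i|P(z_i)|\ \ge\ c\,|P| .
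\]
The last inequality holds because the $z_i$ converge to $d-1$ distinct points, and a nonzero polynomial of degree at most $d-2$ cannot vanish at all of them.

In both cases $\pi_t(P)\ge c\,|\log|t||^{-r}|P|$ for some $r$. The lower bound in Proposition~\ref{prp:estimate} now follows from~\eqref{eq:ratio} and~\eqref{eq:periods}. \qed

\section{Proof of the main result}\label{sec:proof}

\subsection{Isometric covariants of binary forms}
Let $d\ge4$, and let $k$ and $y$ be as in~\eqref{eq:ky}. For $g\in U_2$ we have
\[
R(f_g)=R(g)\otimes\CC[x_3,\dots,x_n]/(x_3^{d-1},\dots,x_n^{d-1}),
\]
and $R(g)_k=V_k$ because $k\le d-2$. Hence $V_k\cdot y$ is the full eigenspace of $B$ in $R(f_g)_d$ for the character of $y$.

\begin{proposition}\label{prp:scalar}
If $\Phi$ is a normalized automorphism, then $d\Phi_o$ acts on $V_k\cdot y\subset T$ as a scalar.
\end{proposition}

\begin{proof}
By Proposition~\ref{prp:sigma}, $d\Phi$ is a $Z$-equivariant automorphism of the vector bundle $T\sT|_\Sigma$. By Lemma~\ref{lmm:stack}, it defines a $G$-equivariant automorphism of the bundle on $U_2$ with fibers $R(f_g)_d$. This automorphism preserves the eigenspaces of $B$. Its restriction to $V_k\cdot y$ is a holomorphic map $u\colon U_2\to\End(V_k)$ with
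\begin{equation}\label{eq:covariant}
u(\gamma\cdot g)=\gamma\,u(g)\,\gamma^{-1}\qquad\text{for all }\gamma\in\GL_2 .
\end{equation}
Since $\Phi$ preserves the Kobayashi metric, we have
\[
\|(u(g)P)\,y\|_{f_g}=\|Py\|_{f_g}\qquad\text{for all }P\in V_k .
\]

Let $g_0$ have exactly $d-1$ distinct roots. Then $d\Delta\ne0$ at $g_0$, so there are local coordinates $(t,t')$ on $V_d$ centered at $g_0$ with $t=\Delta$. For each small $t'$, Proposition~\ref{prp:estimate} gives
\[
|u(t,t')|\ \le\ C\,\bigl|\log|t|\bigr|^{r}\,|t|^{-k/d}=o(|t|^{-1}),
\]
with constants which may depend on $t'$. Therefore the Laurent expansion of $u$ in $t$ has no negative terms, and $u$ extends holomorphically across $g_0$. The forms with fewer than $d-1$ distinct roots, together with $0$, make up a subvariety of codimension $2$ in $V_d$. By Hartogs' theorem $u$ extends to all of $V_d$.

Taking $\gamma$ to be a scalar in~\eqref{eq:covariant}, we get $u(\lambda g)=u(g)$ for all $\lambda\in\CC^*$. Letting $\lambda\to0$, we see that $u$ is constant. By~\eqref{eq:covariant} its value commutes with the irreducible representation of $\GL_2$ on $V_k$, so it is a scalar. The proposition follows on taking $g=x_1^d+x_2^d$.
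\end{proof}

\subsection{Proof of Item~(i)}
By Proposition~\ref{prp:normalize}, it suffices to show that a normalized automorphism $\Phi$ is the identity. Since $d\Phi_o$ commutes with $\Gamma$, it multiplies each basic monomial $v$ by a number $c(v)$, which does not change when the variables are permuted. By Proposition~\ref{prp:sigma}, $c(v)=1$ if $v$ involves at most $m$ variables. If $d=3$, this covers all basic monomials.

Let $d\ge4$, and let $v$ be a basic monomial which involves at least three variables. After permuting the variables, we may write $v=x_1^ax_2^by$, where $a,b$ are the two smallest positive exponents of $v$ and $y$ is a monomial in $x_3,\dots,x_n$. If $y$ had degree $1$, we would have $a=b=1$ and $d=3$. So $k:=a+b\le d-2$, and~\eqref{eq:ky} holds. Proposition~\ref{prp:scalar} gives
\[
c(x_1^ax_2^by)=c(x_1^ky).
\]
The basic monomial $x_1^ky$ involves fewer variables than $v$. By induction $c(v)=1$.

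Thus $d\Phi_o$ is the identity, and so is $\Phi$, by Proposition~\ref{prp:schwarz}. \qed

\subsection{Proof of Item~(ii)}
The argument is the usual one for quotients by groups without pseudo-reflections, cf.~Prill~\cite{prill}. Let $\sT^\circ\subset\sT$ be the open set where $\Pi$ acts freely. By Proposition~\ref{prp:codim}, its complement is an analytic subset of codimension at least $2$, so $\sT^\circ$ is simply connected. No stabilizer contains a pseudo-reflection. Hence, by the Chevalley--Shephard--Todd theorem, $M^\circ:=\sT^\circ/\Pi$ is exactly the smooth locus of $M$.

An automorphism $\phi$ of $M$ preserves $M^\circ$, and therefore it lifts to an automorphism $\Phi$ of $\sT^\circ$ which normalizes $\Pi$. Let $\theta\in\sT$, with image $\bar\theta\in M$. The inverse image in $\sT$ of a small neighborhood of $\phi(\bar\theta)$ is a disjoint union of open sets, each relatively compact in a coordinate chart. If $W$ is a small ball around $\theta$, then $W\cap\sT^\circ$ is connected, so $\Phi$ maps it into one of these sets. Hence $\Phi$ extends holomorphically to $W$.

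The same applies to $\Phi^{-1}$. Thus $\Phi$ extends to an automorphism of $\sT$ which normalizes $\Pi$. By Item~(i) we have $\Phi\in\Pi$, and $\phi$ is the identity. \qed

\subsection{Proof of Item~(iii)}
We claim that two points of $\PP U_n$ have Kobayashi pseudodistance $0$ if and only if they lie in the same $\PGL_n$-orbit. Points in one orbit are joined by a chain of entire curves, because $\PGL_n$ is generated by one-parameter subgroups. Conversely, suppose that the points lie in different orbits, and choose $\theta,\theta'\in\sT$ over them. A chain of discs joining the two points gives a chain of discs in $\sT$ from $\theta$ to a point of $\Pi\theta'$. The set $\Pi\theta'$ is closed and does not contain $\theta$. As $\sT$ is hyperbolic, its Kobayashi distance induces its topology~\cite[\S3.2]{kobayashi}. So the lengths of these chains have a positive lower bound, and the claim follows.

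Hence an automorphism $\Psi$ of $\PP U_n$ permutes the orbits, and it induces an automorphism of $M$. By Item~(ii), $\Psi$ preserves every orbit. Over $M^\circ$ the map $\PP U_n\to M$ is a principal $\PGL_n$-bundle. So on the inverse image of $M^\circ$ we have $\Psi([f])=a([f])\cdot[f]$, for a unique holomorphic map $a$ with values in $\PGL_n$. The complement of this open set has codimension at least $2$ by Proposition~\ref{prp:codim}, and $\PGL_n$ is an affine variety. Therefore $a$ extends holomorphically to $\PP U_n$, and the equality holds everywhere by continuity. \qed

\end{document}
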